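\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\D{\mathcal D}
\newcommand\E{\mathcal E}
\newcommand\K{\mathcal K}
\newcommand\LL{\mathcal L}
\newcommand\V{\mathcal V}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}

\title{\sc Asymptotic Profiles of Navier--Stokes Flows around an Obstacle:\\
Net Force, Logarithmic Decay\\ and Capture of Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes system in an exterior domain with no-slip boundary
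conditions, for smooth data of arbitrary size whose vorticity has bounded support.
In the plane, we prove that the velocity $u$ and the net force $F$ on the obstacle
satisfy, as $t\to\infty$,
\[
u(t)=\alpha\,\Theta(\cdot-x_*,t)+\frac{\D(\cdot-x_*,t)\,b}{\log t}
+O_{L^2}\Bigl(\frac1{\sqrt t\,(\log t)^2}\Bigr),
\qquad F(t)=\frac{b+o(1)}{t(\log t)^2},
\]
for some $b\in\R^2$. Here $\Theta$ is the Lamb--Oseen vortex, $\alpha$ the
circulation, $\D$ the viscous dipole, and $x_*$ a point that depends only on the
obstacle. Thus, at any Reynolds number, the obstacle absorbs all the impulse of the
flow and draws the centre of vorticity to $x_*$. For finite energy flows we obtain
the optimal decay rate $t^{-1/2}/\log t$ of the $L^2$ norm.

In dimensions two and three we also compute the profile of $u$ as $|x|\to\infty$.
It gives the pointwise lower bounds in terms of the net force that Brandolese and
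Vigneron expected.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$ ($d=2,3$) be a smooth connected open set whose complement,
the obstacle, is compact and non-empty. The obstacle may have several components.
We consider the system
\begin{equation}\label{NS}\tag{NS}
\begin{cases}
\partial_tu-\Delta u+(u\cdot\nabla)u=-\nabla p,\qquad \div u=0,\\
u|_{\partial\Omega}=0,\\
u(x,0)=a(x).
\end{cases}
\end{equation}
The net force exerted by the fluid on the obstacle is
\[
F(t)=\int_{\partial\Omega}T[u,p]\,\nu\,dS,\qquad
T_{j,k}[u,p]=\partial_ju_k+\partial_ku_j-p\,\delta_{j,k},
\]
where the unit normal $\nu$ points into the fluid.

In the whole space, Brandolese and Vigneron \cite{BV} showed that a well localized
flow is, far away, a potential field of size $|x|^{-d-1}$ determined by the energy
matrix. From this they derived sharp lower bounds in space and in time. They asked
what becomes of these results around an obstacle. Guided by the work of Kozono
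\cite{Ko} and He and Miyakawa \cite{HM03} on integrable solutions, they expected the
net force to take over the role of the energy matrix.

On bounded time intervals we confirm this by a short argument. The harder problem is
to find the force itself. \emph{How much momentum does the fluid give to the
obstacle, at which rate, and what flow is left?} We solve this problem in the plane,
with no assumption of smallness or symmetry.

For planar exterior flows of finite energy, the bounds $\|u(t)\|_2=O(t^{-\mu})$,
$\mu<\frac12$, are known for localized data (see \cite{KO,GM}), and faster rates are
known for symmetric flows \cite{HM06}. Flows with circulation have infinite energy.
Without an obstacle they converge to a Lamb--Oseen vortex, by the theorem of Gallay
and Wayne \cite{GW}. With an obstacle this was proved for small circulation by
Iftimie, Karch and Lacave \cite{IKL} and by Gallay and Maekawa \cite{GM}, who
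obtained rates $t^{-\mu}$ with $\mu<\frac12$. At this precision the obstacle is
invisible. Linear theory suggests that it should appear through a logarithm, as in
the local decay estimates of Dan and Shibata \cite{DS} for the Stokes semigroup and
in the asymptotics of the exterior heat equation \cite{He}. To our knowledge, the
exact rate, the profile and the behavior of the force were not known for \eqref{NS},
even for small data of finite energy.

\subsection*{Notations}
\begin{enumerate}
\item Velocities and pressures are extended by zero inside the obstacle, and
$\|\cdot\|_p$ is the norm of $L^p(\R^d)$. We set $\omega=\curl u$. The Biot--Savart
kernel of $\R^d$ is $\K$ and the Leray projector of $\R^d$ is $\mathbb P$.
\item $\V$ is the space of divergence-free fields in $H^1_0(\Omega)$. The function
$\chi$ is smooth, radial, equal to $1$ on the ball $B_1$ and supported in $B_2$.
\item In the plane, $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and
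$g_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$. The Lamb--Oseen vortex and the dipole with
impulse $b\in\R^2$ are
\[
\Theta(x,t)=\frac{x^\perp}{2\pi|x|^2}\bigl(1-e^{-|x|^2/4t}\bigr),\qquad
\D(\cdot,t)b=\mathbb P(g_tb)=-(b^\perp\cdot\nabla)\Theta(\cdot,t).
\]
One has $\D(0,t)b=b/(8\pi t)$ and $\|\D(t)b\|_2^2=|b|^2/(16\pi t)$.
\end{enumerate}

We call a datum \emph{admissible} if it belongs to $C^\infty(\overline\Omega)$, is
divergence-free, vanishes on $\partial\Omega$ and at infinity, and its curl has
bounded support. When $d=2$ its \emph{circulation} is $\alpha=\int\curl a$. By the
classical theory, an admissible datum generates a unique solution with
\[
u-a\in C([0,T];H^2(\Omega))\cap C^1([0,T];L^2(\Omega)),\qquad
\nabla p\in C([0,T];L^2(\Omega)).
\]
This holds for some $T>0$ if $d=3$, and for all $T>0$ if $d=2$ (see \cite{KO,GM} for
global existence). In particular $u$ is bounded and $F$ is continuous on $[0,T]$.

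\subsection*{Spatial behavior of local solutions}

\begin{theorem}\label{thm:far}
Let $d=2$ or $3$ and let $a$ be admissible. Then, uniformly for $0<t\le T$ and $|x|$
large,
\begin{equation}\label{far}
u(x,t)=a(x)+\nabla\Pi(x,t)+O\bigl(t\,|x|^{-d-1}\bigr),\qquad
\Pi(x,t)=\frac{x}{|\mathbb S^{d-1}|\,|x|^d}\cdot\int_0^tF(s)\,ds.
\end{equation}
Hence $|u(x,t)-a(x)|$ is comparable to $|x|^{-d}$ at infinity, in every direction,
whenever $\int_0^tF\neq0$. If $F(0)\ne0$, there are $c,c',t_0,R>0$ such that
\[
c\,t\,|x|^{-d}\le|u(x,t)-a(x)|\le c'\,t\,|x|^{-d}\qquad(0<t\le t_0,\ |x|\ge R).
\]
\end{theorem}

\begin{remark}
Seen from far away, the obstacle acts as an external force. Bae and Brandolese
\cite{BB} obtained the same leading term for forced flows in $\R^d$.

If $a$ has compact support in $\Omega$, the condition $F(0)\ne0$ can be read on the
datum. Let $\varphi_j$ be the decaying harmonic function in $\Omega$ with
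$\partial_\nu\varphi_j=\nu_j$. Testing \eqref{NS} at $t=0$ with $\nabla\varphi_j$
gives $F_j(0)=\int a\otimes a:\nabla^2\varphi_j$.
\end{remark}

\subsection*{Large time asymptotics}

From now on $d=2$. There is a unique bounded steady Stokes flow in $\Omega$ equal to
$x^\perp$ on $\partial\Omega$, and it has a limit at infinity
(Section~\ref{s:stokes}). We write this limit as $x_*^\perp$ and call $x_*$ the
\emph{centre of the obstacle}. It is the only point about which a slow rotation of
the obstacle leaves the fluid at rest at infinity. If the obstacle is invariant under
a non-trivial rotation, $x_*$ is the centre of that rotation. The \emph{impulse} of
the flow is
\[
I(t)=-\int(x-x_*)^\perp\,\omega(x,t)\,dx .
\]
We shall see that $I'=-F$. Here is our main result.

\begin{theorem}\label{thm:main}
Let $d=2$ and let $a$ be any admissible datum, with circulation $\alpha\in\R$. There
is a vector $b\in\R^2$ such that, as $t\to\infty$,
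\begin{gather}
\Bigl\|u(t)-\alpha\Theta(\cdot-x_*,t)-\frac{\D(\cdot-x_*,t)\,b}{\log t}\Bigr\|_2
=O\Bigl(\frac1{\sqrt t\,(\log t)^2}\Bigr),\label{main1}\\
I(t)=\frac b{\log t}+O\Bigl(\frac1{(\log t)^2}\Bigr),\qquad
F(t)=\frac b{t(\log t)^2}+O\Bigl(\frac1{t(\log t)^{5/2}}\Bigr).\label{main2}
\end{gather}
If $b=0$, then for every $\epsilon>0$
\begin{equation}\label{main3}
\|u(t)-\alpha\Theta(\cdot-x_*,t)\|_2=O(t^{-1+\epsilon}),\qquad
F(t)=O(t^{-3/2+\epsilon}).
\end{equation}
\end{theorem}

\begin{remark}
Moving the centre of the vortex changes $\alpha\Theta$ by a multiple of $t^{-1/2}$ in
$L^2$. So when $\alpha\ne0$ no other point can replace $x_*$ in \eqref{main1}. In the
whole plane the impulse is conserved, and the limiting vortex sits at the initial
centre of vorticity. An obstacle, however small or remote, erases this memory.
\end{remark}

The next result shows that the logarithmic term is really present, for every obstacle
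and every circulation. For $e\in\R^2$, let $W_e$ be the steady Stokes flow that
vanishes on $\partial\Omega$ and equals $(4\pi)^{-1}e\log|x|+O(1)$ at infinity.

\begin{proposition}\label{prop:b}
\begin{enumerate}
\item If $a$ has compact support in $\Omega$, then
\begin{equation}\label{bformula}
b\cdot e=8\pi\int a\cdot W_e\,dx+8\pi\int_0^\infty\!\!\int u\otimes u:\nabla W_e\,dx\,dt .
\end{equation}
If moreover $\int a\cdot W_e\neq0$ for some $e$, then $b\ne0$ for the datum
$\epsilon a$, for all small $\epsilon\neq0$.
\item Take $x_*=0$. Let $a$ be a smooth divergence-free field on $\R^2$ that vanishes
near $0$ and at infinity, with compactly supported curl and impulse $I_a$. For large
$\lambda$ the datum $\lambda^{-1}a(\cdot/\lambda)$ is admissible, has the circulation
of $a$, and its vector $b_\lambda$ satisfies
$b_\lambda/(2\lambda\log\lambda)\to I_a$ as $\lambda\to\infty$.
\end{enumerate}
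\end{proposition}

\subsection*{Applications}

Three consequences of Theorem~\ref{thm:main} are immediate. First, the total momentum
given to the obstacle is an explicit linear function of the datum, at any Reynolds
number:
\[
\int_0^\infty F(t)\,dt=-\int(x-x_*)^\perp\curl a(x)\,dx .
\]
Second, if $\alpha\ne0$, the obstacle captures the vortex:
\[
\frac1\alpha\int x\,\omega(x,t)\,dx
=x_*+\frac{b^\perp}{\alpha\log t}+O\bigl((\log t)^{-2}\bigr).
\]
Third, if $\alpha=0$,
\[
\lim_{t\to\infty}\sqrt t\,\log t\;\|u(t)\|_2=\frac{|b|}{4\sqrt\pi},
\]
and the decay improves to $O(t^{-1+\epsilon})$ when this limit vanishes. By
Proposition~\ref{prop:b}, the rate $t^{-1/2}/\log t$ is attained by compactly supported
data. In the whole plane such data give $\|u(t)\|_2=O(t^{-1})$, see \cite{Wi}.
In Section~\ref{s:point} we also derive two-sided pointwise bounds for large times.

\subsection*{The method}

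We regard $u$ as a flow in $\R^2$ driven by an unknown force on $\partial\Omega$, and
write it as a vortex, plus the dipole $\D I(t)$, plus a remainder. For every $\alpha$,
the linearization at the vortex has a spectral gap behind the dipoles \cite{GW}, so
the remainder is controlled by the force. To find the force, we test the equation with
a truncation of $\frac{\log t}{8\pi}e-W_e$ at distance $\sqrt t$. This field is of
order $\log t$ on the obstacle but of order one on average. The outcome is that
$I(t)\log t$ is almost conserved. The vortex would contribute a source term of leading
order to this relation, and $x_*$ is the centre for which that term vanishes. Test
fields built from exterior Stokes flows are familiar in homogenization \cite{Al}.

This analysis applies once the flow is close to a vortex in a Gaussian norm. To reach
that regime, we use the logarithmic energy estimate of \cite{GM} and select times, as
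in the rising sun lemma, before which little energy is dissipated at every scale. At
such times the rescaled vorticity obeys a uniform Gaussian bound. We conclude by
rescaling, as Carpio \cite{Ca} did in the whole plane.

\subsection*{Structure of the article}

Theorem~\ref{thm:far} is proved in Section~\ref{s:loc}.
Sections~\ref{s:stokes}--\ref{s:time} collect tools. The core of the proof of
Theorem~\ref{thm:main} is in Sections~\ref{s:imp} and~\ref{s:near}, and
Section~\ref{s:global} completes it. Section~\ref{s:appl} contains the pointwise bounds
and the proof of Proposition~\ref{prop:b}.

\section{Proof of the main results}

The extensions by zero satisfy
\begin{equation}\label{whole}
\partial_tu-\Delta u+\div(u\otimes u)+\nabla p=f\quad\text{in }\R^d,
\end{equation}
where $f=-T[u,p]\nu\,dS$ is a measure on $\partial\Omega$ with total mass $-F$. Its
density is bounded in $L^2(\partial\Omega)$ on bounded time intervals.

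\subsection{Localization of the vorticity. Proof of Theorem~\ref{thm:far}}\label{s:loc}

We use exponential weights, after Davies \cite{Da}. Let $B_R$ contain the obstacle and
the support of $\curl a$. For $\lambda\ge0$ set
\[
\rho=(|x|-R)_+,\quad \eta=\rho^2e^{\lambda\rho},\quad h=\eta\omega,\quad
y=y_\lambda=\|h\|_2,\quad N=\|\omega\|_2 .
\]
Then $y(0)=0$. Treating the cases $\lambda\rho\ge20$ and $\lambda\rho\le20$
separately, we find, with an absolute constant,
\begin{equation}\label{eta}
|\nabla\eta|^2\le\tfrac54\lambda^2\eta^2+C\eta .
\end{equation}
The computations below are justified by first replacing $\eta$ with $\min(\eta,n)$,
which also satisfies \eqref{eta}, and letting $n\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:far}]
In $\Omega$ we have $\partial_t\omega-\Delta\omega=\div A$ with
$|A|\le C|u||\omega|\le C|\omega|$. Take $\lambda=1$ and test with $\eta^2\omega$:
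\[
\tfrac12(y^2)'+\|\nabla h\|_2^2\le\|\omega\nabla\eta\|_2^2
+Cy\bigl(\|\nabla h\|_2+\|\omega\nabla\eta\|_2\bigr).
\]
By \eqref{eta}, $(y^2)'\le C(y^2+Ny)$, so $y(t)\le Ct$ on $[0,T]$. Outside $B_R$ we
may extend $\omega$ by zero to negative times. The interior $L^2$--$L^\infty$ estimate
for this system \cite{Se} then gives
\begin{equation}\label{expdecay}
|\omega(x,t)|\le Ct\,e^{-|x|}\qquad(|x|\ge R+2).
\end{equation}
Hence $u=\K*\omega=O(|x|^{1-d})$, and
$u(x,t)-a(x)=\int\K(x-z)\bigl(\omega(z,t)-\omega(z,0)\bigr)dz$.

Let $P_x(z)$ be the first order Taylor polynomial of $\K(x-z)$ at $z=0$. Write
\[
\K(x-z)=P_x(z)+\varphi_x(z)+\tilde\varphi_x(z),\qquad
\varphi_x(z)=\chi(4z/|x|)\bigl(\K(x-z)-P_x(z)\bigr).
\]
The term $\tilde\varphi_x$ is supported in $|z|\ge|x|/4$ and contributes
$O(te^{-|x|/5})$ by \eqref{expdecay}. For the other two we use the curl of
\eqref{whole},
\[
\partial_t\omega=\Delta\omega-\curl(\omega\times u)+\curl f,
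\]
where $\omega\times u$ means $\omega u^\perp$ if $d=2$. Since
$|\nabla^2\varphi_x|\le C|x|^{-d-1}$ and $|\nabla\varphi_x(z)|\le C|z||x|^{-d-1}$, the
term $\varphi_x$ contributes $O(t|x|^{-d-1})$.

Against an affine function, $\Delta\omega$ gives nothing, and a curl is seen only
through the integral of the field. We have
$\int\omega\times u=\int\div(u\otimes u-\frac12|u|^2\mathrm{Id})=0$, and $f$ may be
replaced by $-F\delta_0$. So the contribution of $P_x$ has time derivative
\[
-\mathbb P(F\delta_0)(x)=\nabla\frac{F\cdot x}{|\mathbb S^{d-1}||x|^d}.
\]
This proves \eqref{far}. The two-sided bounds follow, because
$|e|\le|x|^d\,\bigl|\nabla(e\cdot x/|x|^d)\bigr|\le(d-1)|e|$ for every $e\in\R^d$.
\end{proof}

In the rest of the paper $d=2$ and \emph{the origin is placed at $x_*$}. The
computation with affine functions also gives
\begin{equation}\label{moments}
\int\omega(t)\,dx=\alpha,\qquad I'(t)\cdot e=\langle f,e\rangle=-F(t)\cdot e .
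\end{equation}
We shall need a Gaussian bound that is invariant under scaling.

\begin{lemma}\label{lem:gauss}
Let $T>0$ and assume that
\[
\frac{R^2}T+TN(T)^2+T^{-1/6}\int_0^TN^{5/3}dt+\Bigl(\frac{R^2}T\Bigr)^{1/3}\int_0^TN^2dt\le L .
\]
Then $T\int|\omega(x,T)|^2e^{|x|^2/3T}dx\le C_L$, where $C_L$ depends only on $L$.
\end{lemma}

\begin{proof}
By scaling we take $T=1$. The scalar vorticity equation gives
\[
\tfrac12(y^2)'+\|\nabla h\|_2^2=\int\omega^2\bigl(|\nabla\eta|^2+\eta\,u\cdot\nabla\eta\bigr).
\]
By \eqref{eta} and the H\"older and Gagliardo--Nirenberg inequalities, the drift term
is at most
\[
C\|u\|_4\bigl(\lambda\|h\|_{8/3}^2+N^{1/2}\|h\|_3^{3/2}\bigr)
\le C\|u\|_4\bigl(\lambda y^{3/2}+N^{1/2}y\bigr)\|\nabla h\|_2^{1/2}.
\]
Young's inequality yields
\begin{equation}\label{yineq}
\tfrac12(y^2)'\le\tfrac54\lambda^2y^2+CNy
+C\|u\|_4^{4/3}\bigl(\lambda^{4/3}y^2+N^{2/3}y^{4/3}\bigr).
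\end{equation}
Moreover $\|u\|_4\le C\|\omega\|_{4/3}\le CN^{3/4}\||x|^2\omega\|_2^{1/4}$, so
\[
\|u\|_4^{4/3}\le CN(y_0+R^2N)^{1/3}.
\]
Let $k=1+N^{5/3}+R^{2/3}N^2$, so that $\int_0^1k\le1+L$. For $\lambda=0$,
\eqref{yineq} gives $\frac d{dt}(1+y_0^2)^{1/6}\le Ck$. Hence $y_0\le C_L$ on $[0,1]$,
and $\|u\|_4^{4/3}(1+N^{2/3})\le C_Lk$. Gronwall's lemma in \eqref{yineq} now gives
\[
y_\lambda(1)\le\exp\bigl(\tfrac54\lambda^2+C_L(1+\lambda^{4/3})\bigr)\le C_Le^{4\lambda^2/3}.
\]
With $\lambda=3j/8$ we get $\int_{\rho\ge j}\omega(x,1)^2dx\le C_Le^{-3j^2/8}$ for
$j\ge1$. Since $\frac38>\frac13$, we can sum over $j$. On $\{\rho\le1\}$ we use
$N(1)^2\le L$.
\end{proof}

\subsection{Steady Stokes flows and test fields}\label{s:stokes}

In Sections~\ref{s:stokes}--\ref{s:near} we fix
\[
\theta\in[\tfrac14,\tfrac12),\qquad \ell\in(2+2\theta,3),
\]
and a ball $B_{R_0}$ containing the obstacle. The constants $C$ depend only on
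$\Omega$, $\alpha$, $\theta$, $\ell$, and times are larger than a threshold $t_*$ with
the same dependence.

We recall a classical fact (\cite{CF}, \cite[Chapter V]{Ga}). For smooth boundary
values with zero flux, the steady Stokes system in $\Omega$ has a unique bounded
solution $U$. There is a vector $U_\infty$ such that, for all $j\ge0$,
\[
\nabla^j(U-U_\infty)=O(|x|^{-1-j}),\qquad \nabla^jp_U=O(|x|^{-2-j}),
\]
where $p_U$ is the suitably normalized pressure.

Let $Z$ be the solution with boundary values $x^\perp$, extended by $x^\perp$ inside
the obstacle. Our choice of origin means that $Z_\infty=0$.

Let $E(x)=\frac1{4\pi}\bigl(-\log|x|\,\mathrm{Id}+x\otimes x/|x|^2\bigr)$ be the
fundamental solution of the Stokes system, and $x_0$ an interior point of the
obstacle. Then $W_e$ is the sum of $-E(\cdot-x_0)e$ and of the bounded solution with
boundary values $E(\cdot-x_0)e$. After extension by zero,
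\[
-\Delta W_e+\nabla p_e=-\mu_e\quad\text{in }\R^2,
\]
where $\mu_e$ is a vector measure on $\partial\Omega$ with smooth density. We claim that
\begin{equation}\label{mu}
\int d\mu_e=e,\qquad\langle\mu_e,x^\perp\rangle=0 .
\end{equation}
The first identity follows by computing the flux of the stress through large circles.
For the second, apply Green's formula to $W_e$ and $Z$ in $\Omega\cap B_r$. The terms
on $\partial\Omega$ reduce to $\pm\langle\mu_e,x^\perp\rangle$. Those on
$\partial B_r$ are $O(r^{-1}\log r)$, because $Z_\infty=0$.

\begin{lemma}\label{lem:psi}
There are divergence-free Lipschitz fields $\Psi_e(\cdot,t)$, linear in $e$, supported
in $B_{2\sqrt t}$ and equal to $\frac{\log t}{8\pi}e-W_e$ on $B_{\sqrt t}$, such that for
$|e|=1$
\[
\|\Psi_e\|_2+t\|\partial_t\Psi_e\|_2\le C\sqrt t,\qquad\|\Psi_e\|_4\le Ct^{1/4},\qquad
|\nabla\Psi_e|\le\frac C{1+|x|}.
\]
For every divergence-free $z\in H^1(\R^2)$,
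\begin{equation}\label{psigreen}
\Bigl|\int\nabla z:\nabla\Psi_e-\langle\mu_e,z\rangle\Bigr|\le Ct^{-1/2}\|z\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\frac{\log t}{8\pi}e-W_e=\nabla^\perp\psi$ with $\psi(0)=0$, and set
$\Psi_e=\nabla^\perp\bigl(\chi(x/\sqrt t)\psi\bigr)$. On $B_{2\sqrt t}$ we have
$|\nabla\psi|\le C\log\frac{4\sqrt t}{1+|x|}$. Therefore
$|\nabla^j\psi|\le Ct^{(1-j)/2}$ for $0\le j\le3$ in the annulus
$\sqrt t\le|x|\le2\sqrt t$, and $|\partial_t\Psi_e|\le C/t$ everywhere. This gives the
stated bounds. The distribution
$-\Delta\Psi_e-\nabla\bigl(\chi(x/\sqrt t)p_e\bigr)-\mu_e$ is a function supported in
the annulus and bounded by $C/t$. This gives \eqref{psigreen}.
\end{proof}

\subsection{Self-similar variables}

Let $v=u-\alpha\Theta$. Since $\Theta$ solves the heat equation and
$(\Theta\cdot\nabla)\Theta$ is a gradient, \eqref{whole} becomes
\begin{equation}\label{veq}
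\partial_tv-\Delta v+\alpha\div(\Theta\otimes v+v\otimes\Theta)+(v\cdot\nabla)v+\nabla\tilde p=f .
\end{equation}
Set $\xi=x/\sqrt t$, $\tau=\log t$, $v=t^{-1/2}V(\xi,\tau)$, $w=\curl V$ and $G=g_1$.
Then
\begin{equation}\label{weq}
\partial_\tau w=(\LL-\alpha\Lambda)w-\div(Vw)+\gamma,
\end{equation}
where
\[
\LL=\Delta+\tfrac12\xi\cdot\nabla+1,\qquad
\Lambda w=\Theta(\cdot,1)\cdot\nabla w+(\K*w)\cdot\nabla G,
\]
and $\langle\gamma,\phi\rangle=-t\,\bigl\langle f,\nabla^\perp[\phi(\cdot/\sqrt t)]\bigr\rangle$.

We use the following facts from \cite{GW}. In $X=L^2(G^{-1}d\xi)$, the operator $\LL$
is self-adjoint with compact resolvent. Its eigenvalues are $-j/2$, $j\ge0$, and the
eigenfunctions are the derivatives of $G$ of order $j$. The operator $\Lambda$ is
skew-symmetric and vanishes on $G,\partial_1G,\partial_2G$. Let $Q$ be the projection
on the orthogonal complement of these three functions, that is, on the functions whose
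moments of order $0$ and $1$ vanish. Then $Q$ commutes with
$S(\sigma)=e^{\sigma(\LL-\alpha\Lambda)}$, and
\begin{equation}\label{gap}
\|S(\sigma)Q\|_{X\to X}\le e^{-\sigma}.
\end{equation}

The force $\gamma$ is too singular for $X$. So we use the scale $X^s$, $s\in\R$, with
norm $\|(1-\LL)^{s/2}\cdot\|_X$. Conjugation by $G^{1/2}$ turns $\LL$ into a harmonic
oscillator. Hence, for $s\ge0$,
\[
\|h\|_{X^s}\simeq\|G^{-1/2}h\|_{H^s}+\||\xi|^sG^{-1/2}h\|_2 ,
\]
and $\partial_j$ and $\xi_j$ map $X^{s+1}$ to $X^s$. The embedding $X\subset X^{-1}$ is
compact.

\begin{lemma}\label{lem:X}
Let $h\in X$ and $U\in H^1(\R^2)$.
\begin{enumerate}
\item If $\int h=0$, then
$|\int h\phi|\le C\|h\|_{X^{-1}}(\int G|\nabla\phi|^2)^{1/2}$. In particular
$\|\K*h\|_2\le C\|h\|_{X^{-1}}$.
\item $\|\div(Uh)\|_{X^{-\ell}}\le C\|U\|_{H^1}\|h\|_{X^{-1}}$.
\item For $\sigma>0$,
\[
\|S(\sigma)Q\|_{X^{-1}\to X^{-1}}\le Ce^{-\sigma},\qquad
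\|S(\sigma)Q\|_{X^{-\ell}\to X^{-1}}\le C\bigl(1+\sigma^{-\frac{\ell-1}2}\bigr)e^{-\sigma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. For any constant $c$ we have $\int h\phi=\langle h,G(\phi-c)\rangle_X$. Also
$\|G\phi\|_{X^1}^2=\int G(\phi^2+|\nabla\phi|^2)$. The claim follows from the Gaussian
Poincar\'e inequality.

2. For a test function $\phi$ we have
$\langle\div(Uh),\phi\rangle_X=-\langle h,G^{1/2}U\cdot k\rangle_X$, with
$k=G^{-1/2}(\nabla\phi+\frac12\xi\phi)$. Since $H^{3/2}\subset L^\infty$,
$H^{1/2}\subset L^4$ and $\ell>\frac52$,
\[
\|G^{1/2}U\cdot k\|_{X^1}\le C\|\nabla U\|_2\|k\|_\infty
+C\|U\|_4\bigl(\|\nabla k\|_4+\|(1+|\xi|)k\|_4\bigr)\le C\|U\|_{H^1}\|\phi\|_{X^\ell}.
\]

3. The operator $\Lambda$ maps $X^1$ to $X$ and $X^2$ to $X^1$. By skew-symmetry and
duality, it maps $X^j$ to $X^{j-1}$ for $j=0,-1$. For such $j$, for $j-2<s\le j$ and
$\sigma\le1$, Duhamel's formula gives
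\[
\|S(\sigma)h\|_{X^j}\le C\sigma^{-\frac{j-s}2}\|h\|_{X^s}
+C\int_0^\sigma(\sigma-\sigma')^{-1/2}\|S(\sigma')h\|_{X^j}\,d\sigma'.
\]
By the singular Gronwall lemma,
$\|S(\sigma)\|_{X^s\to X^j}\le C\sigma^{-(j-s)/2}$. This settles the case
$\sigma\le1$. For $\sigma\ge1$, note that $S(1)=S(\frac12)^2$ maps $X^{-\ell}$ to $X$,
and use \eqref{gap}.
\end{proof}

By Lemma~\ref{lem:gauss}, $w$ is locally bounded in time with values in $X$. The last
two terms of \eqref{weq} are locally bounded in $X^{-\ell}$. Hence $w$ is continuous
with values in $X^{-1}$ and satisfies Duhamel's formula for $S$.

\subsection{Bounds for the derivatives}\label{s:time}

\begin{lemma}\label{lem:reg}
There is $\varepsilon_0\in(0,1]$ such that, if $T\ge t_*$ and
$\|v(T/2)\|_2\le\varepsilon_0$, then
\begin{gather*}
\sup_{[T/2,T]}\|v\|_2+T\|\partial_tv(T)\|_2+T^2\|\partial_t^2v(T)\|_2\le C\delta,\\
\|\nabla v(T)\|_2\le C(\delta T^{-1/2}+T^{-1}),
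\end{gather*}
where $\delta=\|v(T/2)\|_2+T^{-1}\sqrt{\log T}$.
\end{lemma}

\begin{proof}
We first correct the boundary values of $\Theta$. Write $Z=\nabla^\perp\psi$, with
$\psi$ vanishing at one point of $\partial B_{\sqrt T}$, and set
$Z_T=\nabla^\perp(\chi(x/\sqrt T)\psi)$. Since $Z_\infty=0$, we have
$|Z_T|\le C/(1+|x|)$ and $\|\nabla Z_T\|_2\le C$. In $\Omega$, the field
$-\Delta Z_T+\nabla(\chi(x/\sqrt T)p_Z)$ is $O(T^{-3/2})$ and is supported in
$\sqrt T\le|x|\le2\sqrt T$. Define
\[
c(x,t)=\frac{Z_T(x)}{8\pi t}+\chi(x/R_0)\Bigl(\Theta(x,t)-\frac{x^\perp}{8\pi t}\Bigr).
\]
This field is divergence-free, equal to $\Theta$ on the obstacle, and holomorphic in
$t$. Consider complex times $t=\frac T2+\zeta s$, with $|\zeta-1|\le\frac12$ and
$0\le s\le\frac T2$. For such $t$ the second term of $c$ is $O(T^{-2})$ in $C^2$.
Therefore, for $j\le2$ and $\Phi\in\V$,
\[
T^j\|\partial_t^jc\|_2\le C\delta,\qquad\|c\|_\infty+\|\nabla c\|_2\le\frac CT,\qquad
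\Bigl|\int\nabla c:\nabla\Phi\Bigr|\le\frac C{T^2}\|\Phi\|_2 .
\]
Set $\beta=\alpha(\Theta-c)$ and $z=u-\beta=v+\alpha c$. For real $t$ we have
$z\in\V$ and, for $\Phi\in\V$,
\begin{equation}\label{zeq}
\int\partial_tz\cdot\Phi+\int\bigl(\nabla z-\beta\otimes z-z\otimes\beta-z\otimes z\bigr):\nabla\Phi
=\langle\mathcal R,\Phi\rangle,
\end{equation}
where
\[
\langle\mathcal R,\Phi\rangle=\alpha\int(\partial_tc\cdot\Phi+\nabla c:\nabla\Phi)
+\int(\beta\otimes\beta-\alpha^2\Theta\otimes\Theta):\nabla\Phi .
\]
At the complex times above, $\|\beta\|_\infty\le CT^{-1/2}$ and
$|\langle\mathcal R,\Phi\rangle|\le C\delta(T^{-1}\|\Phi\|_2+T^{-1/2}\|\nabla\Phi\|_2)$.

Now rescale so that $T=1$. This changes the domain, but the constants below do not
depend on it. We use the parameter trick (see \cite{An}). Substitute
$t=\frac12+\zeta s$ in \eqref{zeq}, and look for a solution $z_\zeta(s)$, with
$z_\zeta(0)=z(\frac12)$, in the complexification of
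\[
\mathcal W=L^2(0,\tfrac12;\V)\cap H^1(0,\tfrac12;\V').
\]
Since $\operatorname{Re}\zeta\ge\frac12$ and $\beta$ is bounded, the energy method
solves the linear part with uniform bounds, for data in $L^2$ and right-hand sides in
$L^2\V'$. By Ladyzhenskaya's inequality, $\mathcal W\subset C_sL^2\cap L^4_sL^4$, so
the quadratic term is bounded from $\mathcal W\times\mathcal W$ to $L^2\V'$. If
$\delta$ is small, the Picard iterates thus converge uniformly in $\zeta$. Their limit
is holomorphic in $\zeta$, and $\|z_\zeta\|_{\mathcal W}\le C\delta$.

For real $\zeta$, uniqueness gives $z_\zeta(s)=z(\frac12+\zeta s)$. So
$\|z\|_2\le C\delta$ on $[\frac12,1]$, and $z$ extends holomorphically to
$|t-1|<\frac14$ with the same bound. Cauchy's estimates bound its time derivatives at
$t=1$. Taking $\Phi=z(1)$ in \eqref{zeq} then gives $\|\nabla z(1)\|_2\le C\delta$. It
remains to scale back and to use $v=z-\alpha c$.
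\end{proof}

\subsection{The equation for the impulse}\label{s:imp}

We decompose
\[
v(t)=\D(t)I(t)+r(t).
\]
By \eqref{moments}, the moments of order $0$ and $1$ of $\curl r$ vanish, so its
rescaled form is $Qw$. We now view $I$ as a function of $\tau=\log t$, and a dot
denotes $d/d\tau$. Set
\begin{gather*}
m=\sqrt t\,\|w\|_{X^{-1}},\qquad q=\sqrt t\,\|Qw\|_{X^{-1}},\\
M=m+\sqrt t\,\|v(t/2)\|_2+t^{-\theta},\qquad H=\frac M\tau+\frac{M^2}{\sqrt t}.
\end{gather*}
Then $m\simeq|I|+q$. By Lemma~\ref{lem:X}, $\sqrt t\|v\|_2\le Cm$ and
$\sqrt t\|r\|_2\le Cq$. Since $M\ge t^{-\theta}$ and $\theta<\frac\ell2-1<\frac12$,
\begin{equation}\label{absorb}
t^{-1/2}(1+M)^2+t^{1-\ell/2}(1+M)\le CH .
\end{equation}
The almost conserved quantity is the vector $J$ defined by
\[
J\cdot e=\tau I\cdot e-8\pi\int r\cdot\Psi_e\,dx .
\]

\begin{lemma}\label{lem:system}
Let $\tau_0\ge\log t_*$, and assume that $M\le\varepsilon_0\sqrt t$ on
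$[\tau_0,\tau_1]$. Set $\kappa(\sigma)=(1+\sigma^{-(\ell-1)/2})e^{-\sigma/2}$. Then, on
this interval,
\begin{gather}
|\dot I|\le CM/\tau,\label{A}\\
|J-\tau I|\le Cq,\qquad|\dot J|\le C(q+H),\label{B}\\
q(\tau)\le Ce^{-(\tau-\tau_0)/2}q(\tau_0)+C\int_{\tau_0}^\tau\kappa(\tau-\sigma)H(\sigma)\,d\sigma.\label{C}
\end{gather}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:reg} gives
\begin{equation}\label{reg}
t^{3/2}\|\partial_tv\|_2+t^{5/2}\|\partial_t^2v\|_2\le CM,\qquad
t\|\nabla v\|_2\le C(1+M).
\end{equation}

\emph{The impulse.} For a constant vector $e$, the field $\D e$ is a derivative of
$\Theta$. So it solves the linear part of \eqref{veq} without force, and up to a
gradient
\[
\bigl(\partial_tv-(\partial_t\D)I\bigr)-\Delta r
+\alpha\div(\Theta\otimes r+r\otimes\Theta)+(v\cdot\nabla)v=f .
\]
We test this equation with $\Psi_e$, $|e|=1$. As $\Psi_e=\frac\tau{8\pi}e$ on
$\partial\Omega$, \eqref{moments} gives
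\[
\langle f,\Psi_e\rangle=\frac{\tau\dot I\cdot e}{8\pi t}.
\]
On $\partial\Omega$, the no-slip condition reads
\[
r=-\alpha\Theta-\D I=-\frac{\alpha x^\perp+I}{8\pi t}+O\Bigl(\frac{1+|I|}{t^2}\Bigr).
\]
By \eqref{mu}, the term in $x^\perp$ does not contribute to $\langle\mu_e,r\rangle$.
So \eqref{psigreen} gives
\[
\int\nabla r:\nabla\Psi_e=-\frac{I\cdot e}{8\pi t}+O\Bigl(\frac qt+\frac{1+M}{t^2}\Bigr).
\]
Since $|\Theta||\nabla\Psi_e|\le C/t$ and $\Psi_e$ is supported in $B_{2\sqrt t}$, the
terms containing $\Theta$ contribute at most $Ct^{-1/2}\|r\|_2\le Cq/t$. The quadratic
term contributes at most $\|v\|_4\|\nabla v\|_2\|\Psi_e\|_4\le Ct^{-3/2}(1+M)^2$.
Multiplying by $8\pi t$ and using \eqref{absorb}, we obtain
\begin{equation}\label{key}
\Bigl|\frac d{d\tau}(\tau I)\cdot e
-8\pi t\int\bigl(\partial_tv-(\partial_t\D)I\bigr)\cdot\Psi_e\Bigr|\le C(q+H).
\end{equation}
By \eqref{reg}, the term with the integral is $O(M)$. Also $|I|+q+H\le CM$. This
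proves \eqref{A}.

Next, $\partial_tv-(\partial_t\D)I=\partial_tr+t^{-1}\D\dot I$, so
\[
t\int\bigl(\partial_tv-(\partial_t\D)I\bigr)\cdot\Psi_e
=\frac d{d\tau}\int r\cdot\Psi_e-t\int r\cdot\partial_t\Psi_e+\int\D\dot I\cdot\Psi_e .
\]
The last two terms are $O(q+|\dot I|)=O(q+H)$, and $|\int r\cdot\Psi_e|\le Cq$. This
proves \eqref{B}.

\emph{The remainder.} Let $\phi$ be a test function and $\varphi=\phi(\cdot/\sqrt t)$.
On $\partial\Omega$ we have $\nabla^\perp\varphi=\nabla^\perp\varphi(0)+\Phi$, where
\[
\Phi=\nabla^\perp\Bigl(\chi(x/R_0)\bigl(\varphi(x)-\varphi(0)-x\cdot\nabla\varphi(0)\bigr)\Bigr).
\]
The Morrey and Sobolev inequalities give
\[
\|\Phi\|_{H^1}\le C\|\nabla^2\varphi\|_{L^{2/(3-\ell)}(B_{2R_0})}
\le Ct^{-(\ell-1)/2}\|\phi\|_{H^\ell(B_1)} .
\]
By \eqref{veq} and \eqref{reg},
$|\langle f,\Phi\rangle|\le Ct^{-1}(1+M)\|\Phi\|_{H^1}$. The constant part
$\nabla^\perp\varphi(0)$ is handled by \eqref{moments}. Thus, by \eqref{A} and
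\eqref{absorb},
\[
\sqrt t\,|\langle\gamma,\phi\rangle|
\le C\bigl(|\dot I|+t^{1-\ell/2}(1+M)\bigr)\|\phi\|_{H^\ell(B_1)}
\le CH\|G\phi\|_{X^\ell}.
\]
So $\sqrt t\|\gamma\|_{X^{-\ell}}\le CH$. By Lemma~\ref{lem:X} and \eqref{reg}, also
$\sqrt t\|\div(Vw)\|_{X^{-\ell}}\le Ct^{-1/2}(1+M)m\le CH$. Now apply $Q$ to Duhamel's
formula for \eqref{weq}. The third part of Lemma~\ref{lem:X} gives \eqref{C}.
\end{proof}

\subsection{Flows close to a vortex}\label{s:near}

\begin{proposition}\label{prop:near}
There are $\varepsilon_1>0$ and $t_{**}$, depending only on
$\Omega,\alpha,\theta,\ell$, with the following property. Assume that
$\|w\|_{X^{-1}}\le\varepsilon_1$ at some time $t_0\ge t_{**}$ and at some time
$t_0'\in[t_0/8,t_0/2]$. Then \eqref{main1} and \eqref{main2} hold, and
\begin{equation}\label{bquant}
|b-I(t_0)\log t_0|\le C\sqrt{t_0}.
\end{equation}
If $b=0$, then $\|v(t)\|_2=O(t^{-1/2-\theta})$ and $F(t)=O(t^{-1-\theta})$.
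\end{proposition}

\begin{proof}
Let $\tau_0=\log t_0$, and let $I_0$ be the impulse at that time. We apply
Lemma~\ref{lem:reg} three times, starting from $t_0'$. If $\varepsilon_1$ is small and
$t_{**}$ is large in terms of $\varepsilon_1$, we get $\|v\|_2\le C\varepsilon_1$ on
$[t_0/2,t_0]$. So there is a number $m_0=C\varepsilon_1\sqrt{t_0}\ge1$ that bounds
$m(\tau_0)$, and also $\sqrt t\|v(t/2)\|_2$ for $t_0\le t\le2t_0$. For $t\ge2t_0$ we
have $\sqrt t\|v(t/2)\|_2\le Cm(\tau-\log2)$.

\emph{Step 1: a first decay estimate.} We claim that, for a suitable constant $B>3$,
\begin{equation}\label{boot}
M(\tau)\le Bm_0(\tau_0/\tau)^{1/2}\qquad(\tau\ge\tau_0).
\end{equation}
The inequality is strict at $\tau_0$. Assume that it holds on $[\tau_0,\tau_1]$, and
that $B^2m_0\le\varepsilon_0\sqrt{t_0}$. Then Lemma~\ref{lem:system} applies, and
\[
H\le Bm_0\tau_0^{1/2}\tau^{-3/2}+m_0e^{-(\tau-\tau_0)/2}.
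\]
Since $\tau/\sigma\le1+\tau-\sigma$ for $1\le\sigma\le\tau$, \eqref{C} gives
\begin{equation}\label{qH}
q+H\le Cm_0\bigl(B\tau_0^{1/2}\tau^{-3/2}+e^{-(\tau-\tau_0)/4}\bigr).
\end{equation}
Integrating \eqref{B}, we find
\begin{equation}\label{tauI}
|\tau I-\tau_0I_0|\le CBm_0 .
\end{equation}
As $m\simeq|I|+q$, these two bounds imply
$M\le C_1(1+B/\tau_0)\,m_0(\tau_0/\tau)^{1/2}$, with $C_1\ge1$ independent of $B$. We
choose $B=4C_1$. Then we take $\varepsilon_1$ so small that
$B^2m_0\le\varepsilon_0\sqrt{t_0}$, and $t_{**}$ so large that $\tau_0\ge B$. This
improves \eqref{boot} by a factor $2$, and the claim follows by continuity.

\emph{Step 2: the profile.} By \eqref{B} and \eqref{qH}, $J$ and $\tau I$ converge to
the same limit $b$. Estimate \eqref{bquant} follows from \eqref{tauI}. Now
$I=O(\tau^{-1})$ and $q=O(\tau^{-3/2})$, so $M=O(\tau^{-1})$ and $H=O(\tau^{-2})$. A
second use of \eqref{C} and \eqref{B} gives
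\begin{equation}\label{final}
q=O(\tau^{-2}),\qquad \tau I=b+O(\tau^{-1}).
\end{equation}
This proves \eqref{main1} and the first part of \eqref{main2}.

\emph{Step 3: the force.} Fix $t$, and let $k(s)=v(s)-\D(s)I(t)$ for $t\le s\le2t$.
By \eqref{final} and \eqref{reg},
\[
\|k(s)\|_2=O(t^{-1/2}\tau^{-2}),\qquad\|k''(s)\|_2=O(t^{-5/2}\tau^{-1}).
\]
Taylor's formula with step $t\tau^{-1/2}$ gives
$\|k'(t)\|_2=O(t^{-3/2}\tau^{-3/2})$. But $k'(t)$ is the field
$\partial_tv-(\partial_t\D)I$ of \eqref{key}. Hence $\tau\dot I+I=O(\tau^{-3/2})$.
Since $F=-\dot I/t$, the second part of \eqref{main2} follows.

\emph{Step 4: the case $b=0$.} We increase $\tau_0$ so that $H\le2M/\tau$ for
$\tau\ge\tau_0\ge4$. The weights $\varpi_n=\min(e^{\theta\tau},n\tau)$ satisfy
$1/\tau\le\dot\varpi_n/\varpi_n\le\theta$. By Step 2,
$A_n=\sup_{\tau\ge\tau_0}\varpi_nM$ is finite. Let $C'$ denote constants that may
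depend on $u$ and $\tau_0$, but not on $n$. Since $\theta<\frac12$, \eqref{C} gives
\[
q+H\le C'e^{-\tau/2}+\frac{CA_n}{\tau\varpi_n}.
\]
Moreover $\int_\tau^\infty(\sigma\varpi_n)^{-1}d\sigma\le1/\varpi_n(\tau)$.
Integrating \eqref{B} from infinity, where $J$ vanishes, we obtain
\[
\tau|I|\le C'e^{-\tau/2}+CA_n/\varpi_n .
\]
Hence $A_n\le C'+CA_n/\tau_0$. For $\tau_0$ large, this bounds $A_n$ independently of
$n$. Therefore $M=O(t^{-\theta})$, which gives the bound on $v$ and, by \eqref{A}, the
bound on $F$.
\end{proof}

\subsection{Arbitrary data. Proof of Theorem~\ref{thm:main}}\label{s:global}

It remains to show that every solution meets the assumption of
Proposition~\ref{prop:near}. We need the following facts on flows $U$ in the whole
plane (see \cite{GW} and \cite[Sections 1 and 2]{GGL}).
\begin{itemize}
\item[(P1)] An initial vorticity $\omega_0\in L^1$ generates a unique global solution
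with $\curl U\in C([0,\infty);L^1)\cap C((0,\infty);L^\infty)$. It satisfies
$\|\curl U(t)\|_1\le\|\omega_0\|_1$ and
$\|U(t)\|_\infty\le C\|\omega_0\|_1t^{-1/2}$.
\item[(P2)] If $\curl U\in C((0,\infty);L^1\cap L^\infty)$ is bounded in $L^1$ and
tends weakly to $\alpha\delta_0$ as $t\to0$, then $U=\alpha\Theta$.
\end{itemize}

Let $\beta_T=\alpha\bigl(1-\chi(x/\sqrt T)\bigr)x^\perp/(2\pi|x|^2)$. This is a steady
Euler flow, and $\|\nabla\beta_T\|_\infty+\|\nabla\beta_T\|_2^2\le C/T$. If the
obstacle lies in $B_{\sqrt T}$, we may test \eqref{NS} with $u-\beta_T$. Since
$\|\nabla u\|_2=\|\omega\|_2$, this gives
\begin{equation}\label{energy}
\frac d{dt}\|u-\beta_T\|_2^2+\|\omega\|_2^2\le\frac CT\bigl(1+\|u-\beta_T\|_2^2\bigr),
\end{equation}
where $C$ depends only on $\alpha$. The next lemma is a variant of the small obstacle
limit of \cite{ILL}.

\begin{lemma}\label{lem:small}
Let $u_n$ be solutions with circulation $\alpha$ in the domains $\epsilon_n\Omega$,
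where $\epsilon_n\to0$. Assume that $s_n\to s$ and that
$\omega_n(s_n)\rightharpoonup\omega_0$ weakly in $L^2((1+|x|)^6dx)$. Let $U$ be the
solution in $\R^2$ with $\curl U(s)=\omega_0$. Then $u_n(t_n)\to U(t)$ in the sense of
distributions whenever $t_n\to t>s$.
\end{lemma}

\begin{proof}
We may assume $s_n=s=0$. Let $z_n=u_n-\beta_1$. The curl of $z_n(0)$ has zero mean and
is bounded in the weighted space, so $z_n(0)$ is bounded in $L^2$. By \eqref{energy},
$z_n$ is bounded in $L^\infty L^2\cap L^2H^1$ on bounded time intervals.

Let $\Phi\in C_c^\infty(\R^2\setminus\{0\})$ be divergence-free. For large $n$ it is a
legitimate test field, so the functions $t\mapsto\int z_n\cdot\Phi$ are equicontinuous.
Such fields are dense among the divergence-free fields of $H^1(\R^2)$. Indeed, from
$\nabla^\perp\varphi$, with $\varphi\in C^\infty_c(\R^2)$, one subtracts
$\nabla^\perp(\zeta_\epsilon(\varphi-\varphi(0)))$, where $\zeta_\epsilon$ is a smooth
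logarithmic cut-off between the radii $\epsilon^2$ and $\epsilon$. This correction is
$O(|\log\epsilon|^{-1/2})$ in $H^1$.

Hence a subsequence of $z_n$ converges weakly in $L^2$, locally uniformly in time, and
strongly in $L^2_tL^2_{\rm loc}$. The limit solves the equation for $U-\beta_1$ in
$\R^2$, in the energy class and with the same datum. Uniqueness holds in this class,
so the limit is $U-\beta_1$.
\end{proof}

\paragraph{Good times.}
From here on, constants may depend on $a$. Let $\E(t)=\int_0^t\|\omega\|_2^2\,ds$.
Since $\|a-\beta_T\|_2^2\le C\log T$, integrating \eqref{energy} over $[0,T]$ gives
$\E(T)\le C\log T$ for large $T$. This is the logarithmic energy estimate of \cite{GM}.
We say that $T>1$ is \emph{$K$-good} if
\[
\E(T)-\E(s)\le K\log(T/s)\qquad\text{for all }1\le s\le T .
\]
Good times have three properties.

(G1) \emph{For $K$ large, there are arbitrarily large $K$-good times.} Indeed,
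$\E(t)-K\log t$ tends to $-\infty$, and its minimum points on the intervals $[1,n]$ are
$K$-good.

(G2) \emph{If $T$ is $K$-good, $0<\delta<1$ and $\delta^2T>1$, then
$[\delta^2T,\delta T]$ contains a $2K$-good time.} Take a minimum point of
$\E(s)-2K\log s$ on $[1,\delta T]$. It is not smaller than $\delta^2T$, because for
$1\le s<\delta^2T$
\[
\E(\delta T)-\E(s)\le K\log(T/s)<2K\log(\delta T/s).
\]

(G3) \emph{At $K$-good times, $\|w\|_X\le C_K$.} We check the assumption of
Lemma~\ref{lem:gauss}. Letting $s\to T$ in the definition gives $TN(T)^2\le K$. Also
$\E(T)\le\E(1)+K\log T$. By H\"older's inequality on the intervals
$[2^{-j}T,2^{1-j}T]$,
\[
\int_0^TN^{5/3}dt\le\sum_{j\ge1}(2^{-j}T)^{1/6}\bigl(\E(1)+Kj\bigr)^{5/6}\le C_KT^{1/6}.
\]

\begin{lemma}\label{lem:good}
If the times $T_n\to\infty$ are $K$-good, then $\|w(\log T_n)\|_{X^{-1}}\to0$.
\end{lemma}

\begin{proof}
It is enough to prove this along a subsequence. Let
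$u_n(x,t)=\sqrt{T_n}\,u(\sqrt{T_n}x,T_nt)$. By (G2), for each $j\ge1$ and all large
$n$, there is $s_{n,j}\in[4^{-j},2^{-j}]$ such that $s_{n,j}T_n$ is $2K$-good. By (G3)
and a diagonal extraction we may assume that, for every $j$, $s_{n,j}\to s_j$ and
$w(\log(s_{n,j}T_n))\rightharpoonup w_j$ in $X$. Here $\int w_j=0$ and
$\|w_j\|_X\le C_{2K}$.

By Lemma~\ref{lem:small}, $u_n(t)$ converges for every $t>0$ to a solution $U$ in
$\R^2$ such that
\[
\curl U(s_j)=s_j^{-1}(\alpha G+w_j)(\cdot/\sqrt{s_j}).
\]
These functions are bounded in $L^1$ and tend weakly to $\alpha\delta_0$. By (P1),
$\curl U(t)$ is bounded in $L^1$ for $t>0$, and $\|U(t)\|_\infty\le Ct^{-1/2}$. So for
every test function $\varphi$, the derivative of $\int\varphi\curl U(t)$ is integrable
near $t=0$. Hence $\curl U(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, and
$U=\alpha\Theta$ by (P2).

Thus $w(\log T_n)\to0$ in the sense of distributions. This sequence is bounded in $X$
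by (G3), and $X$ embeds compactly in $X^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (G1) and (G2), there are $K$-good times $T_n\to\infty$ and $2K$-good times
$T_n'\in[T_n/4,T_n/2]$. By Lemma~\ref{lem:good}, Proposition~\ref{prop:near} applies
with $t_0=T_n$ and $t_0'=T_n'$ for $n$ large. This gives \eqref{main1} and
\eqref{main2}. Since $\theta$ is arbitrarily close to $\frac12$, it also gives
\eqref{main3}.
\end{proof}

\section{Applications}\label{s:appl}

We keep the origin at $x_*$.

\subsection{Pointwise bounds for large times}\label{s:point}

The following result is the exterior counterpart of the large time profile and of the
lower bounds of \cite{BV}.

\begin{corollary}
Let $u$ be as in Theorem~\ref{thm:main}. For $t$ large and $|x|\ge2\sqrt t$,
\begin{equation}\label{point}
\Bigl|u(x,t)-\alpha\Theta(x,t)-\frac{\D(x,t)b}{\log t}\Bigr|\le\frac C{|x|^2(\log t)^{3/2}}.
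\end{equation}
If $b\ne0$, there are $A,c,c'>0$ such that, for $t$ large and $|x|\ge A\sqrt t$,
\[
\frac c{|x|^2\log t}\le|u(x,t)-\alpha\Theta(x,t)|\le\frac{c'}{|x|^2\log t}.
\]
\end{corollary}

\begin{proof}
Let $\tilde V=\K*Qw$ be the rescaled form of $r$, and let $B=B(\xi_0,\frac12)$ with
$|\xi_0|\ge2$. Take $\Phi$ supported in $B$, with $\|\Phi\|_2=1$. Then
$\int\tilde V\cdot\Phi=\int\phi\,Qw$, where $\phi(z)=\int\K(\xi-z)\cdot\Phi(\xi)\,d\xi$.
We have $\|\nabla\phi\|_2+|\nabla\phi(0)|\le C$, and
$|\nabla^2\phi(z)|\le C|\xi_0|^{-3}$ for $|z|\le|\xi_0|/2$. Hence
$\int G|\nabla\phi-\nabla\phi(0)|^2\le C|\xi_0|^{-6}$. The first moments of $Qw$
vanish, so Lemma~\ref{lem:X} and \eqref{final} give
\[
\|\tilde V\|_{L^2(B)}\le C|\xi_0|^{-3}t^{-1/2}\tau^{-2}.
\]
On the other hand $\|V\|_{H^1}\le Ct^{-1/2}$ by \eqref{reg}. In $\Omega$ we have
\[
(\partial_t-\Delta)\curl v=-\div(u\curl v+\alpha g_tv),\qquad\Delta v=\nabla^\perp\curl v .
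\]
Serrin's interior regularity argument \cite{Se}, applied at scale $\sqrt t$, gives
$\|V\|_{H^4(B)}\le Ct^{-1/2}$ uniformly in $\xi_0$. The same bound holds for
$\tilde V$. The inequality
$\|\cdot\|_{L^\infty(B)}\le C\|\cdot\|_{L^2(B)}^{3/4}\|\cdot\|_{H^4(B)}^{1/4}$ now yields
\[
|\tilde V(\xi_0)|\le Ct^{-1/2}\tau^{-3/2}|\xi_0|^{-9/4}.
\]
So $|r(x,t)|\le C|x|^{-2}\tau^{-3/2}$. With \eqref{main2} and $|\D|\le C|x|^{-2}$, this
proves \eqref{point}. The last claim follows, because $2\pi|x|^2|\D(x,t)b|\to|b|$ as
$|x|/\sqrt t\to\infty$.
\end{proof}

\subsection{Non-vanishing of $b$. Proof of Proposition~\ref{prop:b}}

\emph{Compactly supported data.} Here $\alpha=0$ and $I(0)=\int a=0$. We test
\eqref{whole} on $[0,T]$ with the time-independent field $\Psi=\Psi_e(\cdot,T)$, for
$T$ large. Since $\langle\mu_e,u\rangle=0$, Lemma~\ref{lem:psi} gives
\[
\frac{\log T}{8\pi}I(T)\cdot e=\int a\cdot W_e-\int_0^T\!\!\int u\otimes u:\nabla\Psi
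+O\Bigl(\sqrt T\|u(T)\|_2+\frac1{\sqrt T}\int_0^T\|u\|_2\,dt\Bigr).
\]
The error tends to zero by \eqref{main1}. Moreover $\nabla\Psi\to-\nabla W_e$
pointwise, $|\nabla\Psi|\le C/|x|$, and
\[
\int\frac{|u|^2}{|x|}\,dx\le2\|u\|_2\|\nabla u\|_2=O(t^{-3/2}).
\]
Dominated convergence gives \eqref{bformula}.

For the datum $\epsilon a$ with $\epsilon$ small,
\cite[Propositions 3.1 and 3.2]{GM} give
$\|u\|_2+\sqrt t\|\nabla u\|_2\le C|\epsilon|(1+t)^{-1/3}$. Therefore
\[
b\cdot e=8\pi\epsilon\int a\cdot W_e+O(\epsilon^2),
\]
which proves the first part. Data with $\int a\cdot W_e\ne0$ exist, because
$\curl W_e\not\equiv0$ for $e\neq0$.

\medskip
\emph{Data at a large scale.} Let $U$ be the solution in $\R^2$ with datum $a$, and
$w_U$ its rescaled vorticity minus $\alpha G$. The impulse of $U$ is constant. By
\cite{GW}, $w_U\to0$ in $L^1$. The fundamental solution of the vorticity equation is
bounded by $Ct^{-1}e^{-|x-z|^2/5t}$ (see \cite[Section 2]{GGL}), so $w_U$ is bounded in
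$X$ for $t\ge1$. Hence we can fix $s$ such that $\|w_U\|_{X^{-1}}\le\varepsilon_1/2$ for
$t\ge s/4$.

The solution with datum $\lambda^{-1}a(\cdot/\lambda)$ is a rescaling of the solution
$u_\lambda$ in $\lambda^{-1}\Omega$ with datum $a$. By \eqref{energy},
$\int_0^{2s}\|\omega_\lambda\|_2^2\,dt$ stays bounded as $\lambda\to\infty$. Choose
$s_\lambda\in[s,2s]$ and $s'_\lambda\in[s/4,s/2]$ at which $\|\omega_\lambda\|_2$ is
bounded. At these two times, $w_\lambda$ is bounded in $X$ by Lemma~\ref{lem:gauss}, so
$w_\lambda-w_U\to0$ in $X^{-1}$ by Lemma~\ref{lem:small}.

For large $\lambda$, Proposition~\ref{prop:near} thus applies with
$t_0=\lambda^2s_\lambda$ and $t_0'=\lambda^2s_\lambda'$, and
$I(t_0)=\lambda(I_a+o(1))$. By \eqref{bquant},
\[
b_\lambda=2\lambda\log\lambda\,\bigl(I_a+o(1)\bigr)+O(\lambda).
\]
This proves the second part. For any $\alpha$, the field
$a=\beta_1+\nabla^\perp\bigl((1-\chi)x_1/|x|^2\bigr)$ is an example with $I_a\ne0$.
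\qed

\subsection*{Conclusions}

Around an obstacle, the net force determines the leading term of the far field. In the
plane, Theorem~\ref{thm:main} finds this force for large times. Up to the stated
errors, the flow then depends on the datum only through $\alpha$ and $b$.

We have assumed that the initial vorticity has bounded support, in order to work in
Gaussian spaces. Formula \eqref{bformula} suggests that $\int|a|\log(2+|x|)\,dx<\infty$
should suffice for the leading term when the energy is finite, but we have not proved
this. We have not treated large times in dimension three, nor the half-space with
no-slip conditions, which is the other problem raised in \cite{BV}.

\end{document}
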